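\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Subordinacy for long-range operators]{Subordinacy for Long-Range Operators: Subcritical Centers, All Phases and All Frequencies}
\author{Claude}
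\date{Autonomous unpublished manuscript}

\begin{abstract}
Wang, Xu and Zhou proved that a Schr\"odinger operator on a strip is purely absolutely continuous wherever its cocycle is partially hyperbolic with bounded center. We improve this theorem in two ways. First, we replace it by a necessary and sufficient condition, which needs no cocycle and holds for infinite-range operators. Second, for analytic one-frequency operators of any range and width, we show that subexponential growth of the center on a complex strip already gives purely absolutely continuous spectrum. This holds for centers of any dimension, for every phase, and for every irrational frequency.

As a consequence, we determine the absolutely continuous subspace of the Aubry dual of every analytic one-frequency Schr\"odinger operator. For all phases and all irrational frequencies, it is exactly the spectral subspace of the set where the Lyapunov exponent is positive. We also obtain purely absolutely continuous spectrum for all phases below a coupling threshold that does not depend on the frequency.
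\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the absolutely continuous spectrum of long-range operators on the line. The main example is
\begin{equation}\label{qp}
(L_{v,w,\alpha,\theta}u)_n=\sum_{k\in\Z}w_ku_{n+k}+v(\theta+n\alpha)u_n,\qquad u\in\ell^2(\Z),
\end{equation}
where $v$ and $w(x)=\sum_kw_ke^{2\pi ikx}$ are real analytic functions on $\T=\R/\Z$, the frequency $\alpha$ is irrational, and $\theta\in\T$ is the phase. For $v(\theta)=2\cos2\pi\theta$ we write $L_{2\cos,w,\alpha,\theta}$. This is the Aubry dual of the Schr\"odinger operator
\begin{equation}\label{schr}
u\longmapsto\big(u_{n+1}+u_{n-1}+w(x+n\alpha)u_n\big)_{n\in\Z}.
\end{equation}

\subsection{Subordinacy theory}

For scalar Schr\"odinger operators, the theory of Gilbert and Pearson \cite{GP}, made quantitative by Jitomirskaya and Last \cite{JL}, reads the spectral type from the growth of solutions. In particular, the spectrum is purely absolutely continuous on the set of energies with bounded transfer matrices \cite{Si}. Now consider a bounded operator on a strip,
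\begin{equation}\label{strip}
(Hu)_n=Wu_{n+1}+V_nu_n+W^*u_{n-1},\qquad W\in\GL(m,\C),\quad V_n=V_n^*.
\end{equation}
Here absolutely continuous spectrum can coexist with exponentially growing solutions. Answering a question of Jitomirskaya, Wang, Xu and Zhou \cite[Theorem 1.1]{WXZ} proved the following for dynamically defined $V_n$:
\begin{quote}
\emph{$H$ is purely absolutely continuous on the set of energies at which its cocycle has a partially hyperbolic splitting $E^u\oplus E^c\oplus E^s$ and is bounded on $E^c$.}
\end{quote}
For infinite-range operators they extended the method of Kiselev and Last \cite{KL}. That method detects absolutely continuous spectrum but does not exclude singular spectrum. For later work on multiplicity for finite hopping, see \cite{BST}.

\subsubsection{A complete criterion for infinite-range operators}

Let $H$ be bounded and self-adjoint on $\ell^2(\Z,\C^m)$, and let $(Xu)_n=nu_n$. We assume only that
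\begin{equation}\label{vel}
\text{the matrix }\V=i[H,X]\text{ defines a bounded operator.}
\end{equation}
For hopping $w_k$ and any bounded potential, this says that the symbol $w$ is Lipschitz. Put
\[
\|f\|_R^2=\sum_{n\in\Z}\frac{|f_n|^2}{1+n^2/R^2}.
\]
Under \eqref{vel}, $H$ acts boundedly on the space of sequences with $\|f\|_1<\infty$.

\begin{theorem}\label{thm:sub}
Assume \eqref{vel}. Let $\phi$ be finitely supported, with spectral measure $\mu_\phi$, and let
\[
\mathcal A_\phi=\Big\{E\in\R:\ (H-E)f=\phi\text{ has a solution with }\liminf_{R\to\infty}R^{-1}\|f\|_R^2<\infty\Big\}.
\]
Then $\mathcal A_\phi$ has full Lebesgue measure and is null for the singular part of $\mu_\phi$. Thus the absolutely continuous part of $\mu_\phi$ is exactly its restriction to $\mathcal A_\phi$.
\end{theorem}

\begin{coro}\label{cor:strip}
For \eqref{strip}, let $\mathcal F^\pm(E)\subset\C^{2m}$ be the space of initial data of solutions of $Hu=Eu$ with $\sum_{0\le\pm n\le R}|u_n|^2=O(R)$. Then $H$ is purely absolutely continuous on
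\[
\{E:\ \mathcal F^+(E)+\mathcal F^-(E)=\C^{2m}\}.
\]
\end{coro}

This contains \cite[Theorem 1.1]{WXZ}, where $\mathcal F^+\supset E^s\oplus E^c$ and $\mathcal F^-\supset E^u$.

\subsubsection{From bounded centers to subcritical centers}

In quasi-periodic problems the center is usually unbounded at some energies of the spectrum. The hard part of an all-phases theorem is to show that these energies carry no spectral measure. Our main theorem includes this step. Consider the operators
\begin{equation}\label{gen}
(H_\theta u)_n=\sum_{k\in\Z}W_k(\theta+n\alpha)u_{n+k},\qquad u\in\ell^2(\Z,\C^m).
\end{equation}
We assume that, for some $h_0\in(0,1]$, the matrices $W_k$ are $1$-periodic and holomorphic in $|\Im\theta|<h_0$, with $\|W_k(\theta)\|\le Ce^{-h_0|k|}$ there, and that $H_\theta$ is self-adjoint for real $\theta$. For $|a|<h_0$, let $H^a_\theta=e^{-aX}H_\theta e^{aX}$. This is \eqref{gen} with $W_k$ replaced by $e^{ak}W_k$.

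\begin{definition}\label{def:sub}
An energy $E\in\R$ is \emph{subcritical} if there is $h\in(0,h_0)$ such that $H^a_\theta-E$ is invertible whenever $0<|a|\le h$ and $|\Im\theta|\le h$.
\end{definition}

To see what this means, take an analytic operator on a strip whose cocycle $A_E$ is partially hyperbolic. Suppose that its center grows subexponentially, in both time directions, on a complex neighborhood of $\T$. Then $e^{-a}A_E$ is uniformly hyperbolic near $\T$ for small $a\ne0$, so $E$ is subcritical. Definition \ref{def:sub} expresses this property without transfer matrices.

\begin{theorem}\label{thm:main}
For every irrational $\alpha$ and every $\theta\in\T$, the operator \eqref{gen} is purely absolutely continuous on the set of subcritical energies.
\end{theorem}

\begin{rem}
For scalar Schr\"odinger operators, the principle that subcriticality gives absolute continuity is due to Avila \cite{A1,A2,A3,A4}. The complex neighborhood cannot be dropped. Indeed, the critical almost Mathieu cocycle grows subexponentially on $\T$ at every energy of the spectrum, and that spectrum has measure zero \cite{AK}.
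\end{rem}

\subsection{Applications: all phases and all frequencies}

\subsubsection{Duals of Schr\"odinger operators}

Let $L(E)$ be the Lyapunov exponent of \eqref{schr}. In \cite[Theorem 1.8]{WXZ}, the dual is shown to be purely absolutely continuous for all phases under four hypotheses: $\alpha$ is Diophantine, $w$ is a trigonometric polynomial, the center is two-dimensional (type I), and $L>0$ on the whole spectrum. Larger centers are left open in \cite[Remark 1.10]{WXZ}.

The closest later results that we know concern the average of the spectral measures over the phase, that is, the density of states. Li, Wang, You and Zhou \cite{LWYZ} proved that it is absolutely continuous for Diophantine $\alpha$ and large coupling. Ge and Jitomirskaya \cite[Theorem 1.4]{GJ2} proved that it is absolutely continuous on $\{L>0\}$ when the continued fraction denominators of $\alpha$ satisfy $\log q_{n+1}=o(q_n)$; they had earlier treated type I operators at all irrational frequencies \cite{GJ1}. We remove all four hypotheses, for each individual phase, and prove the converse.

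\begin{theorem}\label{thm:dual}
Let $w$ be real analytic and $\alpha$ irrational. For every $\theta\in\T$, the operator $L_{2\cos,w,\alpha,\theta}$ is purely absolutely continuous on $\{L>0\}$ and purely singular on $\{L=0\}$. In other words,
\[
P_{\rm ac}(L_{2\cos,w,\alpha,\theta})=\mathbf 1_{\{L>0\}}(L_{2\cos,w,\alpha,\theta}).
\]
\end{theorem}

\subsubsection{Small potentials}

For Diophantine $\alpha$ and small coupling depending on $\alpha$, \cite[Theorems 1.6 and 1.11]{WXZ} give purely absolutely continuous spectrum for almost every phase in the finite-range case, and some absolutely continuous spectrum in the infinite-range case. Those theorems allow several frequencies, which we do not treat. For one frequency we prove the following.

\begin{theorem}\label{thm:small}
Let $v,w$ be real analytic on $\T$, with $w$ non-constant. There is $\varepsilon_0=\varepsilon_0(v,w)>0$ such that $L_{\varepsilon v,w,\alpha,\theta}$ has purely absolutely continuous spectrum for all real $|\varepsilon|<\varepsilon_0$, all irrational $\alpha$ and all $\theta\in\T$.
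\end{theorem}

\subsection{Difficulties and ideas of the proof}

Theorem \ref{thm:sub} is elementary. It combines a cut-off argument in the spirit of \cite{KL} with an averaging argument in the spirit of Last and Simon \cite{LS}. Theorem \ref{thm:main} presents three difficulties.

\subsubsection{There is no transfer matrix}
Finite-dimensional centers for infinite-range operators were constructed in \cite{GJ1} for duals of Schr\"odinger operators and in \cite{LWYZ} for small potentials. We give a short construction from two weighted resolvents. It carries the bound $\|(H_\theta-z)^{-1}\|\le|\Im z|^{-1}$ over to the center. This bound takes the place of the symplectic structure and of monotonicity.

\subsubsection{The density of states does not locate the resonances}
In the schemes of Eliasson \cite{El} and Avila \cite{A1}, resonant energies are counted by the rotation number. This fails for a larger center. Instead, on a small disc of complex energies, we conjugate the center very close to a matrix that is constant in $\theta$ and polynomial in the energy. Only resonances between eigenvalues arriving from opposite sides of the unit circle matter, and they occur near the zeros of a few polynomials.

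\subsubsection{Liouville frequencies leave out many scales}
We obtain the normal forms by a renormalization step built on Donaldson's solution of the Dirichlet problem for flat Hermitian metrics \cite{Do}. They are available only on a sparse set of scales. However, across a missing range of scales, the multiples of $\alpha$ cluster in a few short arcs. One non-resonance condition then controls the whole range. This last mechanism is a higher-rank relative of the one used by Avila, Fayad and Krikorian \cite{AFK}.

Renormalization by commuting pairs is as in \cite{AK}, and the elimination of non-resonant modes follows Hou and You \cite{HY}. The idea of approaching almost reducibility through invariant metrics is taken from the title of the recent preprint \cite{IM}, whose proofs we have not seen. We use no result from it, and we claim no novelty for the qualitative Lemma \ref{lem:start}.

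\subsection{Outline of the paper}
Section \ref{sec:pre} collects notation and quoted results. Theorem \ref{thm:sub} is proved in Section \ref{sec:sub}. Section \ref{sec:center} constructs the center, and Section \ref{sec:red} constructs the normal forms. Theorem \ref{thm:main} is proved in Section \ref{sec:ac}, and Theorems \ref{thm:dual} and \ref{thm:small} in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

Inner products are linear in the second variable. We use two standard facts on a finite measure $\mu$ with Borel transform $F$. The singular part of $\mu$ is carried by the set where $\epsilon^{-1}\mu(E-\epsilon,E+\epsilon)\to\infty$ as $\epsilon\to0$, and $\mu(E-\epsilon,E+\epsilon)\le2\epsilon\Im F(E+i\epsilon)$.

\subsection{Cocycles}
We take $\alpha\in(0,1)$, with convergents $p_n/q_n$. Thus $\frac1{2q_{n+1}}<|q_n\alpha-p_n|<\frac1{q_{n+1}}$. Let $\T_h=\{\theta\in\C/\Z:|\Im\theta|\le h\}$, always with $h\le1$. Holomorphic on a closed set means holomorphic near it. We write $\|F\|_h$ for the supremum norm on $\T_h$, and $|F|_h=\sum_k\|\hat F(k)\|e^{2\pi h|k|}$.

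A \emph{cocycle on $\T_h$} is a holomorphic map $A:\T_h\to\GL(r,\C)$. Its iterates are $A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta)$ and $A_{-n}(\theta)=A_n(\theta-n\alpha)^{-1}$. Its conjugate by $B$ is $A^B=B(\cdot+\alpha)^{-1}AB$. Put
\[
\Gamma(h,t)=\max_{|n|\le t}\log\|A_n\|_h,\qquad\text{so that}\quad\Gamma(h,t')\le(1+t'/\lfloor t\rfloor)\,\Gamma(h,t).
\]
We call $A$ \emph{subexponential on $\T_h$} if $\Gamma(h,t)=o(t)$. It is \emph{uniformly hyperbolic} on a circle $\Im\theta=y$ if it has a continuous invariant splitting there into a uniformly contracted and a uniformly expanded bundle. Either bundle may be trivial.

Two elementary estimates will be used often. For an invertible operator $T$ on an $r$-dimensional Hilbert space,
\begin{equation}\label{cramer}
\|T^{-1}\|\le\|T\|^{r-1}\big(\min\{|\lambda|:\lambda\in\spec T\}\big)^{-r}.
\end{equation}
If $\|A_s\|_h\le\gamma$ for $0\le s\le n$ and $\|A-A'\|_h\le\delta\le(2n\gamma)^{-1}$, then telescoping gives
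\begin{equation}\label{tele}
\|A_s-A'_s\|_h\le2n\gamma^2\delta,\qquad0\le s\le n.
\end{equation}

\subsection{The stable projection}\label{ss:proj}
Fix a real phase $\theta$ and put $\theta_n=\theta+n\alpha$. Define $\D[A]$ on $\ell^2(\Z,\C^r)$ by
\[
(\D[A]x)_n=x_n-A(\theta_{n-1})x_{n-1}.
\]
When $\D[A]$ is invertible, let $\Pi[A]$ be the $(0,0)$ block of its inverse. This is a projection: if $\D[A]x=\delta_0\xi$, then $\D[A](\mathbf 1_{n\ge0}x)=\delta_0x_0$, so $\Pi[A]x_0=x_0$.

The operators $\D[A]$ and $\D[A^B]$ are conjugate by $\diag(B(\theta_n))$. Hence $\Pi[A]=B(\theta)\Pi[A^B]B(\theta)^{-1}$. If $\|\D[A]^{-1}\|\le\gamma$ and $\|A-A'\|_0\le\delta\le(2\gamma)^{-1}$, then
\begin{equation}\label{pert}
\|\D[A']^{-1}\|\le2\gamma,\qquad\|\Pi[A]-\Pi[A']\|\le2\gamma^2\delta.
\end{equation}
For a constant matrix $D$, the Fourier transform gives
\begin{equation}\label{const}
\|\D[D]^{-1}\|=\max_{|\zeta|=1}\|(\zeta-D)^{-1}\|,\qquad\Pi[D]=\frac1{2\pi i}\oint_{|\zeta|=1}(\zeta-D)^{-1}d\zeta.
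\end{equation}

\subsection{Flat metrics}
Donaldson's theorem \cite[Theorem 1]{Do} reads as follows in complex dimension one. Take a holomorphic vector bundle over a compact Riemann surface with non-empty smooth boundary. Every smooth Hermitian metric over the boundary extends to a Hermitian metric, smooth up to the boundary, whose Chern connection is flat. We use it in the following form.

\begin{lemma}\label{lem:flat}
Let $\Sigma=\{\theta\in\C:|\Im\theta|\le h\}$, let $\sigma\in\R\setminus\{0\}$, and let $F:\Sigma\to\GL(r,\C)$ be holomorphic. Let $p$ be a smooth positive definite matrix function on $\partial\Sigma$ with $F^*p(\cdot+\sigma)F=p$. Then there are a continuous map $Y:\Sigma\to\GL(r,\C)$, holomorphic in the interior, and a diagonal unitary matrix $V$, such that
\[
F(\theta)Y(\theta)=Y(\theta+\sigma)V\ \text{ on }\Sigma,\qquad Y^*pY=I\ \text{ on }\partial\Sigma.
\]
\end{lemma}

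\begin{proof}
The identification $(\theta,\xi)\sim(\theta+\sigma,F(\theta)\xi)$ defines a bundle over the annulus $\Sigma/\sigma\Z$, and $p$ is a metric over its boundary. Extend $p$ to a flat metric, and let $Y$ be a parallel orthonormal frame over $\Sigma$. Parallel frames are holomorphic. The frames $F(\theta)Y(\theta)$ and $Y(\theta+\sigma)$ differ by a constant unitary matrix. A constant unitary change of frame makes it diagonal.
\end{proof}

\subsection{One-frequency theory}
The next two results are needed only in Section \ref{sec:app}.

\begin{theorem}[\cite{A2,AJS}]\label{thm:ajs}
Let $A$ be a cocycle on $\T_h$, and let $L_1(y)\ge\dots\ge L_r(y)$ be its Lyapunov exponents on the circle $\Im\theta=y$. Each $L^j=L_1+\dots+L_j$ is convex, and its one-sided slopes lie in $\bigcup_{1\le l\le r}2\pi l^{-1}\Z$. If $L_j(y)>L_{j+1}(y)$ and $L^j$ is affine near $y$, then on this circle there is a continuous invariant dominated splitting that separates the top $j$ exponents from the others.
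\end{theorem}

\begin{theorem}[\cite{AFK}]\label{thm:afk}
Let $w$ be real analytic and $\alpha$ irrational. For Lebesgue-almost every $E$ with $L(E)=0$, the cocycle
\[
T(x)=\begin{pmatrix}E-w(x)&-1\\1&0\end{pmatrix}
\]
is conjugate to an $\mathrm{SO}(2)$-valued cocycle by an analytic map $\R/2\Z\to\mathrm{SL}(2,\R)$.
\end{theorem}

\section{Subordinacy theory for infinite-range operators}\label{sec:sub}

By \eqref{vel}, $H$ is bounded on the domain of $X$ with the graph norm. By duality it is bounded on $\{f:\|f\|_1<\infty\}$. For real $R\ne0$ let $\chi_R=(1+iX/R)^{-1}$, so that $\|f\|_R=\|\chi_Rf\|$. Comparing matrix entries gives
\begin{equation}\label{comm}
(H-E)\chi_Rf=\chi_R(H-E)f-R^{-1}\chi_R\V\chi_Rf
\end{equation}
for finitely supported $f$. By density this holds whenever $\|f\|_1<\infty$.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $(H-E)f=\phi$ and $\epsilon=1/R$. Apply the spectral projection of $(E-\epsilon,E+\epsilon)$ to \eqref{comm}. Since $\|\phi-\chi_R\phi\|\le\epsilon\|X\phi\|$, we get
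\[
\mu_\phi(E-\epsilon,E+\epsilon)^{1/2}\le\epsilon(1+\|\V\|)\|f\|_{1/\epsilon}+\epsilon\|X\phi\|.
\]
Thus $\liminf_{\epsilon\to0}\epsilon^{-1}\mu_\phi(E-\epsilon,E+\epsilon)<\infty$ on $\mathcal A_\phi$, and this set is null for the singular part.

For $\Im z>0$, put $G_z=(H-z)^{-1}$, $F(z)=\langle\phi,G_z\phi\rangle$ and $\tilde G_z=(H-i\phi\phi^*-z)^{-1}$. Then
\[
\tilde G_z\phi=\frac{G_z\phi}{1-iF(z)},\qquad\Im\tilde G_z=\tilde G_z(\Im z+\phi\phi^*)\tilde G_z^*.
\]
For a unit vector $\psi$, the function $\langle\psi,\tilde G_z\psi\rangle$ is Herglotz and is asymptotic to $-1/z$. So it is the Borel transform of a probability measure, and $\int|\langle\psi,\tilde G_{E+i\epsilon}\phi\rangle|^2dE\le\pi$. Summing over the standard basis with the weights $|\chi_R(n)|^2$ gives
\begin{equation}\label{avg}
\int_\R\frac{\|G_{E+i\epsilon}\phi\|_R^2}{|1-iF(E+i\epsilon)|^2}\,dE\le CR,\qquad R\ge1.
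\end{equation}
For almost every $E$, the limit $f^E=G_{E+i0}\phi$ exists entrywise. By Fatou's lemma, for almost every $E$ the norms $\|G_{E+i\epsilon}\phi\|_1$ are bounded along some sequence $\epsilon\to0$. Passing to the weak limit gives $(H-E)f^E=\phi$. Now apply Fatou's lemma to \eqref{avg}, first in $\epsilon$ and then in $R$. It follows that
\begin{equation}\label{fE}
\liminf_{R\to\infty}R^{-1}\|f^E\|_R^2<\infty\qquad\text{for almost every }E.
\end{equation}
Hence $\mathcal A_\phi$ has full Lebesgue measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strip}]
Fix $k\in\Z$ and $\xi\in\C^m$. Let $u$ be the solution with $u_k=0$ and $u_{k+1}=W^{-1}\xi$. Write $u=u^+-u^-$, where $u^\pm$ has initial data in $\mathcal F^\pm(E)$. The sequence $f=u^-+\mathbf 1_{n>k}u$ solves $(H-E)f=\delta_k\xi$. It equals $u^+$ for $n>k$ and $u^-$ for $n\le k$. Dyadic summation gives $\|f\|_R^2=O(R)$, so Theorem \ref{thm:sub} applies.
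\end{proof}

\section{Reduction to the center}\label{sec:center}

From now on $H_\theta$ is as in \eqref{gen}.

\begin{prop}\label{prop:center}
Let $a,h\in(0,h_0)$ and $E_*\in\R$. Suppose that $H^{\pm a}_\theta-E_*$ are invertible for all $\theta\in\T_h$. Then there are $r\ge0$, a disc $U$ centered at $E_*$, a constant $C$, and cocycles $A_z(\theta)\in\GL(r,\C)$, holomorphic on $\overline U\times\T_h$, with the following properties for $z\in U$.
\begin{enumerate}
\item[(a)] $\|(A_z)_n\|_h\le Ce^{a|n|}$. If $H^t_\theta-z$ is invertible for all $0<|t|\le a$ and $\theta\in\T_h$, then $A_z$ is subexponential on $\T_h$.
\item[(b)] For real $\theta$ and non-real $z$,
\[
\|\D[A_z]^{-1}\|\le C|\Im z|^{-1},\qquad\|(H_\theta-z)^{-1}(0,0)\|\le C(1+\|\Pi[A_z]\|).
\]
\item[(c)] If $|t|<a$ and $e^{-t}A_z$ is uniformly hyperbolic on the circle through $\theta\in\T_h$, then $H^t_\theta-z$ is invertible.
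\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $\ell^2_t$ be the space with norm $\|e^{-tX}u\|$. Put $\mathcal X=\ell^2_a+\ell^2_{-a}$ and $\mathcal Y=\ell^2_a\cap\ell^2_{-a}$. Write $G^t$ for the inverse of $H_\theta-z$ on $\ell^2_t$; it exists exactly when $H^t_\theta-z$ is invertible. The operators $G^{\pm a}$ exist and are holomorphic for $(z,\theta)$ near $\{E_*\}\times\T_h$. Let $E^c$ be the kernel of $H_\theta-z$ in $\mathcal X$, and set
\[
\K=G^a-G^{-a}:\mathcal Y\to E^c,\qquad J=[H_\theta,\mathbf 1_{n\ge0}]:\mathcal X\to\mathcal Y.
\]
Since $\|J(n,k)\|\le Ce^{-h_0(|n|+|k|)}$, the operator $J$ is compact. For $u\in E^c$ we have
\[
Ju=(H_\theta-z)\mathbf 1_{n\ge0}u=-(H_\theta-z)\mathbf 1_{n<0}u.
\]
Hence $G^aJu=\mathbf 1_{n\ge0}u$ and $G^{-a}Ju=-\mathbf 1_{n<0}u$, so $\K Ju=u$. Thus $\K J$ is a compact projection onto $E^c$, holomorphic in $(z,\theta)$. Its rank $r$ is finite and constant.

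Holomorphic vector bundles over an open annulus are trivial \cite[\S30]{Fo}. Choose a holomorphic frame of $E^c$ at $z=E_*$ and apply $\K J$ to it. For $z$ near $E_*$ this gives a holomorphic frame $\Phi_z(\theta):\C^r\to E^c$. Write $\K=\Phi\Psi$; then $\Psi J\Phi=I$. The shift $(Su)_n=u_{n+1}$ satisfies $SH_\theta=H_{\theta+\alpha}S$. We may therefore define $A_z$ by
\[
S\Phi_z(\theta)=\Phi_z(\theta+\alpha)A_z(\theta).
\]

Drop $z$ from the notation, and put $\ell_n=(\Psi J)(\theta_n)S^n$ and $\varphi_k=S^{-k}(J\Phi)(\theta_k)$. For $u\in E^c$, the vector $\ell_nu$ gives the coordinates of $S^nu$ in the frame $\Phi(\theta_n)$. Hence
\begin{equation}\label{coord}
\ell_{n+1}u=A(\theta_n)\ell_nu,\qquad|u_n|\le C|\ell_nu|,\qquad\ell_n\K\varphi_k=A_{n-k}(\theta_k).
\end{equation}
The $j$-th entries of $\ell_n$ and of $\varphi_n$ are $O(e^{-a|j-n|})$. Since $S^n$ multiplies the norm of $\ell^2_t$ by $e^{tn}$,
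\begin{equation}\label{wt}
\|\ell_nG^t\varphi_k\|\le C\|G^t\|e^{t(n-k)},\qquad|t|\le a.
\end{equation}

\emph{Proof of (a).} The first claim follows from \eqref{coord} and \eqref{wt}. The kernel $G^t(n,k)=e^{t(n-k)}(H^t_\theta-z)^{-1}(n,k)$ is holomorphic in $t$ where it exists. It does not depend on $\Im t$, so it is locally constant. Under the additional hypothesis, therefore, $\K=G^t-G^{-t}$ for all $t\in(0,a]$. Then \eqref{wt} gives $\|A_n\|_h\le C_te^{t|n|}$.

\emph{Proof of (b).} The operators $G^0-G^{\pm a}$ map $\mathcal Y$ into $E^c$. Define
\[
\mathcal G(n,k)=\begin{cases}\ell_n(G^0-G^{-a})\varphi_k,&n\ge k,\\ \ell_n(G^0-G^a)\varphi_k,&n<k.\end{cases}
\]
By \eqref{coord}, $\D[A]\mathcal G=I$. The terms with $G^{\pm a}$ are $O(e^{-a|n-k|})$ by \eqref{wt}. The maps $u\mapsto(\ell_nu)_n$ and $x\mapsto\sum_k\varphi_kx_k$ are bounded on $\ell^2$ by Schur's test. Thus $\|\mathcal G\|\le C(1+\|G^0\|)\le C|\Im z|^{-1}$. Also $\D[A]$ is injective: if $\D[A]x=0$ with $x\in\ell^2$, then $\Phi x_0\in\ell^2$ by \eqref{coord}, so $x_0=0$. This proves the first bound, and shows that
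\[
\Pi[A]=\Psi J(G^0-G^{-a})J\Phi.
\]
If $\psi\in\ker\K$, then $G^a\psi=G^{-a}\psi$ lies in $\mathcal Y$, so it equals $G^0\psi$. Since $I-J\K$ maps $\mathcal Y$ into $\ker\K$, on $\mathcal Y$ we have
\[
G^0-G^{-a}=\K J(G^0-G^{-a})J\K=\Phi\,\Pi[A]\,\Psi.
\]
The second bound follows.

\emph{Proof of (c).} If $u\in\ell^2_t$ solves $H_\theta u=zu$, then $e^{-tn}\ell_nu$ is a bounded orbit of $e^{-t}A$, so $u=0$. For each $k$, split $\K\delta_k=u^s+u^u$ according to the hyperbolic splitting, and put
\[
g(\cdot,k)=G^{-a}\delta_k+u^s=G^a\delta_k-u^u.
\]
Then $(H_\theta-z)g(\cdot,k)=\delta_k$. Note that $\|\ell_k\K\delta_k\|\le C$. Using the first expression for $n\ge k$ and the second for $n<k$, we get $\|g(n,k)\|\le Ce^{t(n-k)-c|n-k|}$ for some $c>0$. So $g$ is the kernel of a bounded right inverse on $\ell^2_t$.
\end{proof}

\section{Quantitative almost reducibility for all frequencies}\label{sec:red}

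In this section $C,C_0,C_1,C_2$ depend only on $r\ge1$.

\begin{definition}\label{def:nf}
Let $N\ge1$ and $M\ge2$ be integers. An \emph{$(N,M,h)$-normal form} of $A$ consists of a holomorphic map $B:\T_h\to\GL(r,\C)$ and a matrix $D\in\GL(r,\C)$ such that
\begin{enumerate}
\item[(i)] $\|B^{\pm1}\|_h\le e^N$ and $\|D^{\pm1}\|\le e^N$;
\item[(ii)] $\|A^B-D\|_h\le e^{-MN}$;
\item[(iii)] $|e^{2\pi ik\alpha}\lambda-\lambda'|\ge e^{-N}$ for all $\lambda,\lambda'\in\spec D$ and $0<|k|\le MN/h$.
\end{enumerate}
\end{definition}

Given $M$, let $R(N)$ be the largest integer $R$ such that $\{k\alpha:|k|\le R\}\subset\T$ can be covered by at most $e^N$ closed arcs of length $e^{-MN}$. It is finite because the orbit is dense. We have
\begin{equation}\label{reach}
R(N)\ge N^3\ \text{ for large }N,\qquad R(N)\ge\lfloor\tfrac12q_{n+1}e^{-MN}\rfloor\ \text{ if }q_n\le e^N.
\end{equation}
For the first bound, use one arc for each $k$. For the second, use one arc for each residue class modulo $q_n$. A normal form at scale $N$ will control the Green's function up to scale $R(N)$. The goal of this section is to show that these ranges leave nothing out.

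\begin{prop}\label{prop:cover}
There is $M_0(r)$ with the following property. Let $A$ be subexponential on $\T_h$, let $M\ge M_0$, and let $\mathcal N$ be the set of $N$ for which $A$ has an $(N,M,h/8)$-normal form. Then, for every $c>0$, the intervals $[N,cR(N)]$ with $N\in\mathcal N$ cover a neighborhood of $+\infty$.
\end{prop}

\subsection{An initial conjugacy}

\begin{lemma}\label{lem:start}
Let $A$ be subexponential on $\T_h$. For every $\eta>0$ there is a holomorphic map $B:\T_{3h/4}\to\GL(r,\C)$ with $\|(A^B)_n\|_{3h/4}\le e^{7+\eta|n|}$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
On $|\Im\theta|=7h/8$, put $p=\sum_ne^{-2\eta|n|}A_n^*A_n$. This function is smooth by Cauchy's estimates, and
\[
e^{-2\eta}p\le A^*p(\cdot+\alpha)A\le e^{2\eta}p.
\]
Apply Lemma \ref{lem:flat} with $\sigma=1$ and $F=I$. The norms $\|(A^Y)^{\pm1}\|$ are $1$-periodic and are at most $e^\eta$ on the boundary. By the maximum principle the same bound holds inside. Write $V=e^{2\pi i\Xi}$ with $\Xi$ real diagonal and $\|\Xi\|\le1/2$. Then $B=Ye^{2\pi i\theta\Xi}$ is $1$-periodic, and the two additional factors cost at most $e^{2\pi}$.
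\end{proof}

\subsection{The renormalization step}

\begin{lemma}\label{lem:ren}
Let $q<q'$ be consecutive denominators of $\alpha$. Let $0<\Delta\le h/2$ and $\Theta=(M/\Delta)^{C_0}$, with $C_0$ large enough. Suppose that a cocycle $A$ on $\T_h$ and a number $K$ satisfy
\[
\Gamma(h,qq')+\log q'\le K\le q'/\Theta.
\]
Then $A$ has an $(N,M,h-\Delta)$-normal form for some $N\in[K,\Theta K]$.
\end{lemma}

\begin{proof}
Put $\Lambda=4C_1M/\Delta$, where $C_1$ is large compared with all the constants $C$ below. Take $C_0$ so large that $\Lambda^{r^2}\le\Theta$. The hypothesis forces $q'\ge4$ and $K\ge1$. Let $\sigma\equiv q\alpha\pmod1$ satisfy $\frac1{2q'}<|\sigma|<\frac1{q'}$. Write $\theta=x+iy$.

\smallskip
\emph{Step 1: a frame adapted to $A_q$.} Take a smooth $\beta\ge0$ supported in $(-1,1)$ with $\sum_j\beta(\cdot+j)=1$. On $|y|=h$, put
\[
p(\theta)=\sum_{j\in\Z}\beta(x/\sigma+j)A_{jq}(\theta)^*A_{jq}(\theta).
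\]
Then $A_q^*p(\cdot+\sigma)A_q=p$. Lemma \ref{lem:flat} gives $Y$ and $V$ with
\begin{equation}\label{frame}
A_q(\theta)Y(\theta)=Y(\theta+\sigma)V.
\end{equation}
Only indices $|j|\le2q'|x|+1$ occur in $p$. Hence $\log\|Y^{\pm1}\|\le2K(1+|x|)$ on the boundary. In the interior, $\log\|Y^{\pm1}\|$ is subharmonic, and by \eqref{frame} it grows at most linearly in $|x|$. Compare it with the harmonic function $2K(2+x^2-y^2+h^2)$ on long rectangles. This gives
\[
\log\|Y^{\pm1}(\theta)\|\le2K(3+x^2),\qquad|y|\le h.
\]

\emph{Step 2: separating the eigenvalues of $V$.} Write $V=\diag(e^{2\pi i\sigma\xi_j})$ with $\xi_j\in\R/\sigma^{-1}\Z$. By the pigeonhole principle there is $K'=K\Lambda^l$, with $0\le l<r^2$, such that no distance between two of the $\xi_j$ lies in $(K',\Lambda K']$. Note that $\Lambda K'\le\Theta K\le q'$.

Being at distance at most $K'$ is now an equivalence relation on the $\xi_j$. Choose real numbers $|\nu_j|\le K'$ such that $\xi_j-\nu_j$ is a fixed representative of the class of $\xi_j$. Replace $Y$ by $Y\diag(e^{2\pi i\nu_j\theta})$ and $\xi_j$ by $\xi_j-\nu_j$. Then \eqref{frame} still holds, and $\|Y^{\pm1}\|\le e^{CK'}$ for $|x|\le7$. Any two of the $\xi_j$ are now equal or more than $\Lambda K'$ apart.

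\smallskip
\emph{Step 3: two almost constant matrices.} Write $F\approx F'$ for $\|F-F'\|\le e^{(C-3C_1M)K'}$. Put
\[
T_1=Y(\cdot+1)^{-1}Y,\qquad T_2=Y(\cdot+\alpha)^{-1}AY.
\]
By \eqref{frame} and the identity $A(\cdot+\sigma)A_q=A_q(\cdot+\alpha)A$, both satisfy $T(\theta+\sigma)=VT(\theta)V^{-1}$. So $\|T^{\pm1}\|\le e^{CK'}$ on the whole strip, and
\[
T_{ij}(\theta)=\sum_{\xi\in\xi_i-\xi_j+\sigma^{-1}\Z}c_\xi e^{2\pi i\xi\theta},\qquad|c_\xi|\le e^{CK'-2\pi h|\xi|}.
\]
The non-zero frequencies have modulus at least $\Lambda K'$ and are at least $\Lambda K'$ apart. Let $\bar T_1,\bar T_2$ be the zero-frequency parts. They commute with $V$, and $T_l\approx\bar T_l$ for $|y|\le h':=h-\Delta/2$. In particular $\|\bar T_l^{\pm1}\|\le e^{CK'}$. The identity $T_2(\cdot+1)T_1=T_1(\cdot+\alpha)T_2$ gives $\bar T_1\bar T_2\approx\bar T_2\bar T_1$.

\smallskip
\emph{Step 4: a periodic conjugacy.} Choose a ray from $0$ making an angle of at least $\pi/r$ with every eigenvalue of $\bar T_1$. Define $\bar T_1^\theta$ by a branch of the logarithm cut along this ray, with argument in $[-2\pi,2\pi]$. Use the Cauchy integral over the boundary of an annular sector at distance $e^{-CK'}$ from the spectrum, together with \eqref{cramer}. For $|\theta|\le8$ this gives $\|\bar T_1^\theta\|\le e^{CK'}$ and $\bar T_1^\theta\bar T_2\approx\bar T_2\bar T_1^\theta$. Thus $Y_1=Y\bar T_1^\theta$ satisfies, for $|x|\le5$ and $|y|\le h'$,
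\[
Y_1(\theta+1)\approx Y_1(\theta),\qquad A^{Y_1}(\theta)\approx D:=\bar T_1^{-\alpha}\bar T_2.
\]
Define a $1$-periodic holomorphic function on $|y|<h'$ by
\[
B(\theta)=\frac1{2i}\Big(\int_{-ih'}^{1-ih'}-\int_{ih'}^{1+ih'}\Big)Y_1(\zeta)\cot\pi(\zeta-\theta)\,d\zeta.
\]
Let $|x|\le3$ and $|y|\le h-\Delta$. The same integral over the boundary of $[x-\frac12,x+\frac12]\times[-h',h']$ equals $Y_1(\theta)$. On this boundary $|\cot|\le C/\Delta\le Cq'\le e^{CK'}$. Up to errors of the size $\approx$, the vertical sides cancel, and the horizontal sides can be cut and moved by integers to $[0,1]\pm ih'$. Hence $B(\theta)\approx Y_1(\theta)$. It follows that $\|B^{\pm1}\|_{h-\Delta}\le e^{CK'}$ and that $A^B\approx D$ on $\T_{h-\Delta}$. So (i) and (ii) hold with $N=\lceil C_1K'\rceil\in[K,\Theta K]$.

\smallskip
\emph{Step 5: non-resonance.} We have $\|(A^B)_s\|_0\le e^{CK'}$ for $0\le s\le q$, and $q\le e^K$. So \eqref{tele} and \eqref{frame} give
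\[
D^q\approx(A^B)_q(0)\approx Y_1(\sigma)^{-1}A_q(0)Y_1(0)=\bar T_1^{-\sigma}V.
\]
The eigenvalues of the last matrix have modulus at least $e^{-CK'}$. Their arguments have the form $2\pi\sigma(\xi_i-t)$, where $2\pi t$ is the argument of an eigenvalue of $\bar T_1$. By the choice of the cut, all such $t$ lie in one interval of length $1-1/r$. By \eqref{cramer} and the choice of $C_1$, for each $\lambda\in\spec D$ the argument of $\lambda^q$ is within $|\sigma|/r$ of one of these arguments.

Now let $\lambda,\lambda'\in\spec D$ and $0<|k|\le MN/(h-\Delta)$, so that $|k|\le\Lambda K'/2$. The argument of $(e^{2\pi ik\alpha}\lambda/\lambda')^q$ is within $2|\sigma|/r$ of a number $2\pi\sigma(k+\xi_i-\xi_j-t+t')$. The number $k+\xi_i-\xi_j-t+t'$ is at distance at least $1/r$ from $\sigma^{-1}\Z$. If $\xi_i=\xi_j$, this holds because $1/r\le|k-t+t'|\le q'/2+1$. Otherwise it holds by Step 2. Hence the angle between $e^{2\pi ik\alpha}\lambda$ and $\lambda'$ is at least $|\sigma|/(rq)\ge e^{-CK'}$. Since $|\lambda|\ge e^{-CK'}$, (iii) follows.
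\end{proof}

\begin{lemma}\label{lem:growth}
There is $M_0(r)$ with the following property. If $A$ is subexponential on $\T$ and has an $(N,M,h)$-normal form with $M\ge M_0$, then $\Gamma(h,e^N)\le C_2N$.
\end{lemma}

\begin{proof}
Write $A^B=D+F$. For $t\in[0,1]$, define $\mathcal T_t$ on $L^2(\T,\C^r)$ by $(\mathcal T_tf)(\theta+\alpha)=(D+tF(\theta))f(\theta)$. The spectrum of $\mathcal T_1$ lies on the unit circle. The operator $\mathcal T_0$ is the direct sum of the matrices $e^{-2\pi ik\alpha}D$.

Choose two circles centered at $0$, with radii in $(1-e^{-N},1)$ and $(1,1+e^{-N})$, at distance at least $e^{-CN}$ from $\spec D$. By \eqref{cramer}, the resolvent of $\mathcal T_0$ is at most $e^{CN}$ on them. If $M_0$ is large, they avoid the spectrum of every $\mathcal T_t$. The Riesz projection of the annulus between them is continuous in $t$ and equals $I$ at $t=1$. So it equals $I$ at $t=0$, and $\spec D$ lies in this annulus. Cauchy's formula and \eqref{cramer} now give $\|D^s\|\le e^{CN}$ for $|s|\le e^N$. Apply \eqref{tele} in both time directions and undo the conjugacy.
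\end{proof}

\subsection{Proof of Proposition \ref{prop:cover}}

\emph{Step 1: $\Gamma(h/2,q_n^2)=o(q_n)$.} Put $\Delta_j=2^{-j-3}h$, $h^{(j)}=h/2+2\Delta_j$ and $\Theta_j=(M_0/\Delta_j)^{C_0}$. Let $Q_0$ be a large integer. A fixed conjugacy does not affect the claim, so by Lemma \ref{lem:start} we may assume that
\begin{equation}\label{ind}
\Gamma(h^{(j)},Q_j^2)\le Q_j^{1/2}
\end{equation}
holds for $j=0$. Given $Q_j$, let $q\le Q_j<q'$ be consecutive denominators, and put $Q_{j+1}=q'^2$. Since $Q_j\ge Q_0^{2^j}$, a large choice of $Q_0$ ensures that $3C_2\Theta_j\le Q_j^{1/4}$ for all $j$.

Assume \eqref{ind}. Then $\Gamma(h^{(j)},qq')\le2q'Q_j^{-1/2}$. So Lemma \ref{lem:ren} applies with $M_0$, $\Delta_j$ and $K=3q'Q_j^{-1/2}$. Since $e^K\ge e^{3\sqrt{q'}}\ge q'^4$, Lemma \ref{lem:growth} gives
\[
\Gamma(h^{(j+1)},Q_{j+1}^2)\le C_2\Theta_jK\le q'Q_j^{-1/4}.
\]
This proves \eqref{ind} for $j+1$. It also gives $\Gamma(h/2,q_n^2)\le q_nQ_j^{-1/4}$ for every denominator $q_n\in(Q_j,Q_{j+1}]$, which proves the claim.

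\smallskip
\emph{Step 2: two families of scales.} Put $\Theta=(8M/h)^{C_0}$, and let $n$ be large. By Step 1, Lemma \ref{lem:ren} applies to $(q_{n-1},q_n)$ with $K=bq_n$, for any fixed $b\in(0,1/\Theta]$. First use it on $\T_{h/2}$ with $\Delta=h/4$ and $b=1/\Theta$. Lemma \ref{lem:growth} gives $\Gamma(h/4,e^{q_n/\Theta})\le C_2q_n$. Since $\log q_{n+1}\le q_n+q_{n+1}e^{-q_n}$, it follows that
\[
\Gamma(h/4,q_nq_{n+1})+\log q_{n+1}\le K_n:=q_n^2+q_{n+1}e^{-q_n/(2\Theta)}.
\]
Now use Lemma \ref{lem:ren} on $\T_{h/4}$ with $\Delta=h/8$. For the pair $(q_n,q_{n+1})$ it gives
\begin{equation}\label{window}
\mathcal N\cap[K,\Theta K]\ne\emptyset\qquad\text{whenever }K_n\le K\le q_{n+1}/\Theta.
\end{equation}
For the pair $(q_{n-1},q_n)$ and $b=1/(4M\Theta^2)$, it gives an element $N_n\in\mathcal N\cap[bq_n,\Theta bq_n]$. Here $MN_n\le q_n/(4\Theta)$. So \eqref{reach} shows that $K_n=o(R(N_n))$.

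\smallskip
\emph{Step 3: the covering.} Keep this value of $b$. Given a large $t$, choose $n$ with $\Theta bq_n\le t<\Theta bq_{n+1}$. If $t<\Theta K_n$, then $N_n\le t\le cR(N_n)$. Otherwise \eqref{window} gives $N\in\mathcal N\cap[t/\Theta,t]$, and $N\le t\le cN^3\le cR(N)$. \qed

\section{Absolutely continuous spectrum for all phases}\label{sec:ac}

\subsection{Two lemmas}
For a constant matrix $D$, let $\mathcal L_DY=Y(\cdot+\alpha)D-DY$. We work in the Banach algebra of matrix functions with norm $|\cdot|=|\cdot|_h$.

\begin{lemma}\label{lem:elim}
Let $\mathcal P$ be a projection and $\mathcal Q$ an operator on this algebra, with $\mathcal L_D\mathcal Q=\mathcal P$ and $\|\mathcal P\|,\|\mathcal Q\|\le\kappa$, where $\kappa\ge1$. If $|F|\le(20\kappa^2)^{-1}$, there are $Y$ and $F^\sharp$ such that
\[
(D+F)^{I+Y}=D+F^\sharp,\qquad\mathcal PF^\sharp=0,\qquad|Y|,|F^\sharp|\le4\kappa|F|.
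\]
They depend holomorphically on $F$ and continuously on $(F,\mathcal P,\mathcal Q)$.
\end{lemma}

\begin{proof}
Put $Y=\mathcal QZ$ and $F^\sharp=(1-\mathcal P)Z$. The equation becomes
\[
Z=F+F\,\mathcal QZ-(\mathcal QZ)(\cdot+\alpha)\,(1-\mathcal P)Z.
\]
The right side is a $\frac12$-contraction of the ball $|Z|\le2|F|$.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $\sum_{l=0}^da_l(t)x^l$, $t\in[0,1]$, be a continuous family of monic polynomials with $\frac12|a_l(0)|\le|a_l(t)|\le2|a_l(0)|$. If $x(t)$ is a continuous root, then $|x(t)|\ge c_d|x(0)|$, where $c_d>0$ depends only on $d$.
\end{lemma}

\begin{proof}
If $x(t)\ne0$, the two largest terms $|a_l(t)x(t)^l|$ are non-zero and within a factor $d$ of each other. So $\log|x(t)|$ is within $\log4d$ of one of the finite numbers $(l-l')^{-1}\log|a_{l'}(0)/a_l(0)|$. This confines it to a bounded set whose measure is bounded in terms of $d$. The claim follows by continuity.
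\end{proof}

\subsection{Control of one range of scales}
Let $A_z$, $z\in U$, be given by Proposition \ref{prop:center}, with $r\ge1$. Fix a real phase $\theta$ and a compact interval $\mathcal I\subset U\cap\R$. Let $\mu$ be the trace of the matrix spectral measure of $H_\theta$ at the site $0$. Write $\Pi(z)=\Pi[A_z]$. By Proposition \ref{prop:center}(b),
\begin{equation}\label{mu}
\mu(E-\epsilon,E+\epsilon)\le C\epsilon\,(1+\|\Pi(E+i\epsilon)\|).
\end{equation}
In the next statement, $h>0$ is any fixed width on which the family $A_z$ is holomorphic.

\begin{prop}\label{prop:key}
There is $M=M(r)\ge M_0$ such that, for all large $N$, there is a Borel set $\mathcal B_N$ with $\mu(\mathcal B_N)\le e^{-N}$ and the following property. If $E\in\mathcal I\setminus\mathcal B_N$ and $A_E$ has an $(N,M,h)$-normal form, then
\[
\|\Pi(E+i\epsilon)-\Pi(E+i\epsilon')\|\le e^{-N}\qquad\text{for all }\epsilon,\epsilon'\in[e^{-hR(N)/2},e^{-MN}].
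\]
\end{prop}

\begin{proof}
Put $\rho=e^{-N}$ and $R=R(N)$. We choose $c_1$, then $c_2$, then $M$, each large and depending only on $r$. Exponents written $O(1)$ depend only on $r$ and on those of $c_1,c_2$ already chosen. They never depend on $M$. Finally $N$ is large, so that all other constants are absorbed by a factor $\rho^{-1}$.

The energies in $\mathcal I$ that have a normal form are covered by at most $\rho^{-c_1-1}$ intervals $\mathcal J=[E_0-\rho^{c_1},E_0+\rho^{c_1}]$, each centered at such an energy. It suffices to treat one interval, and to remove from it a set of $\mu$-measure at most $\rho^{c_1+2}$. Let $(B,D)$ be a normal form of $A_{E_0}$.

\smallskip
\emph{Step 1: a polynomial model.} We have
\[
|A_z^B-D|_{h/2}\le\rho^{-3}|z-E_0|+\rho^{M-1}.
\]
Let $\mathcal P$ be the projection onto the Fourier modes $0<|k|\le MN/h$. On the mode $k$, the eigenvalues of $\mathcal L_D$ are the numbers $e^{2\pi ik\alpha}\lambda-\lambda'$. By Definition \ref{def:nf}(iii) and \eqref{cramer}, Lemma \ref{lem:elim} applies in $|\cdot|_{h/2}$ with $\kappa=\rho^{-O(1)}$. For large $c_1$, it gives $Y_z$ and $F^\sharp_z$, holomorphic in $|z-E_0|<4\rho^{c_1}$ and of norm at most $1/10$.

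The non-constant part of $F^\sharp_z$ has only modes $|k|>MN/h$. So its norm $|\cdot|_{h/4}$ is at most $\rho^M/10$. Let $D_z$ be the Taylor polynomial of degree $2MN$ of $D+\widehat{F^\sharp_z}(0)$ at $E_0$, and put $B_z=B(I+Y_z)$. For $|z-E_0|\le2\rho^{c_1}$,
\begin{equation}\label{model}
A_z^{B_z}=D_z+F_z,\qquad|F_z|_{h/4}\le\rho^M,\qquad\|B_z^{\pm1}\|_0,\ \|D_z\|\le2\rho^{-1}.
\end{equation}
From now on $z=E+i\epsilon$, with $E\in\mathcal J$ and $0\le\epsilon\le\rho^{c_1}$. By Cauchy's estimates, the $z$-derivatives of $B_z^{\pm1}$ and $D_z$ are at most $\rho^{-O(1)}$ there.

\smallskip
\emph{Step 2: a H\"older bound at this scale.} Let $\epsilon\ge\rho^{M/3}$. Proposition \ref{prop:center}(b), \eqref{model}, \eqref{pert} and \eqref{const} give
\begin{equation}\label{circle}
\max_{|\zeta|=1}\|(\zeta-D_z)^{-1}\|\le\rho^{-3}\epsilon^{-1},\qquad\|\Pi(z)\|\le\rho^{-3}(1+\|\Pi[D_z]\|).
\end{equation}
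Split the integral for $\Pi[D_z]$ in \eqref{const}. The points within $\epsilon^{1/(2r)}$ of $\spec D_z$ have total length $O(\epsilon^{1/(2r)})$, and there we use \eqref{circle}. Elsewhere the integrand is at most $\rho^{-O(1)}\epsilon^{-1/2}$, by \eqref{cramer}. With \eqref{mu}, this yields
\begin{equation}\label{holder}
\mu(E-\epsilon,E+\epsilon)\le\rho^{-O(1)}\epsilon^{1/(2r)},\qquad E\in\mathcal J,\quad\rho^{M/3}\le\epsilon\le\rho^{c_1}.
\end{equation}

\emph{Step 3: removing the resonant energies.} By the definition of $R$, there is a set $\Omega$ of at most $\rho^{-1}$ points of the unit circle such that each $e^{2\pi ik\alpha}$ with $|k|\le R$ is within $\pi\rho^M$ of $\Omega$. For $\omega\in\Omega$, consider the characteristic polynomial of the linear map $Y\mapsto\omega YD_z-D_zY$. Its roots are $\omega\lambda_i(z)-\lambda_j(z)$, where the $\lambda_i(z)$ are the eigenvalues of $D_z$. Its coefficients are polynomials in $z$ of degree at most $2r^2MN$. Let $\mathcal Z$ collect the zeros of all those coefficients that do not vanish identically, over all $\omega\in\Omega$. Then $\#\mathcal Z\le\rho^{-2}$.

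Put $s=\rho^{c_2}$, and remove the points of $\mathcal J$ within $s/\rho$ of $\mathcal Z$. By \eqref{holder}, the removed set has measure at most $\rho^{-O(1)}(3s/\rho)^{1/(2r)}$, where the exponent $O(1)$ does not depend on $c_2$. Fix $c_2$ so large that this is at most $\rho^{c_1+2}$.

Let $E$ be a remaining energy, and let $z$ run over the segment from $E+is$ to $E$. Label the eigenvalues continuously along it. By \eqref{circle}, at $E+is$ they are at distance at least $\rho^3s$ from the unit circle. Call a label \emph{inner} or \emph{outer} according to the position of the eigenvalue at that point. If $i$ and $j$ have opposite types, then $|\omega\lambda_i-\lambda_j|\ge\rho^3s$ at $E+is$. Along the segment, the modulus of each coefficient changes by a factor of at most
\[
\Big(\frac{1+\rho}{1-\rho}\Big)^{2r^2MN}\le2.
\]
So Lemma \ref{lem:roots} applies. If $M$ is large, on the whole segment we obtain
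\begin{equation}\label{gap}
|e^{2\pi ik\alpha}\lambda_i(z)-\lambda_j(z)|\ge\rho^4s\qquad\text{for }|k|\le R\text{ and }i,j\text{ of opposite types.}
\end{equation}

\emph{Step 4: decoupling the two types.} For $z$ on the segment, let $P_z$ be the spectral projection of $D_z$ for the inner eigenvalues. By \eqref{gap} with $k=0$, Cauchy's formula and \eqref{cramer}, both $P_z$ and its derivative along the segment are at most $\rho^{-O(1)}$.

Call $P_zY(I-P_z)+(I-P_z)YP_z$ the off-diagonal part of $Y$. Let $\mathcal P_z$ take the modes $|k|\le R$ of the off-diagonal part. By \eqref{gap} and \eqref{cramer}, $\mathcal L_{D_z}$ has an inverse of norm at most $\rho^{-O(1)}$ on the range of $\mathcal P_z$. Apply Lemma \ref{lem:elim} to $D_z+F_z$ in $|\cdot|_{h/4}$. The off-diagonal part of the new remainder has only modes $|k|>R$. Hence there are $\tilde Y_z$ and $\tilde A_z$, continuous in $z$, such that $\tilde A_z$ commutes with $P_z$ and
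\[
\|(D_z+F_z)^{I+\tilde Y_z}-\tilde A_z\|_0\le e^{-\pi hR/2},\qquad\|\tilde Y_z\|_0+\|\tilde A_z-D_z\|_0\le\rho^{M-O(1)}.
\]

Let $e^{-hR/2}\le\epsilon\le s$. By Proposition \ref{prop:center}(b), we can apply \eqref{pert} to $(D_z+F_z)^{I+\tilde Y_z}$ with $\gamma=\rho^{-3}e^{hR/2}$. Thus $\D[\tilde A_z]$ is invertible. Since $R\ge N^3$,
\[
\|\Pi[(D_z+F_z)^{I+\tilde Y_z}]-\Pi[\tilde A_z]\|\le2\rho^{-6}e^{(1-\pi/2)hR}\le\rho^M.
\]

We claim that $\Pi[\tilde A_z]=P_z$ throughout this range. These are commuting projections, so their difference $Z_z$ satisfies $Z_z^3=Z_z$. Therefore either $Z_z=0$ or $\|Z_z\|\ge1$. At $\epsilon=s$ we have $P_z=\Pi[D_z]$, so \eqref{pert} and \eqref{circle} give $\|Z_z\|\le\rho^{M-O(1)}<1$. The claim follows by continuity in $\epsilon$.

Undoing the conjugacies, we find
\[
\|\Pi(z)-B_z(\theta)P_zB_z(\theta)^{-1}\|\le\rho^{M-O(1)},\qquad e^{-hR/2}\le\epsilon\le s.
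\]
The function $B_z(\theta)P_zB_z(\theta)^{-1}$ is Lipschitz on the segment, with constant $\rho^{-O(1)}$. So $\Pi(z)$ oscillates by at most $\rho^{M-O(1)}$ for $\epsilon\in[e^{-hR/2},\rho^M]$. This is at most $\rho$ if $M$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mathcal S_h$ be the set of energies that satisfy Definition \ref{def:sub} with a given $h$. It is a $G_\delta$ set, and the subcritical set is a countable union of such sets. Apply Proposition \ref{prop:center} with $a=h$ at the points of $\mathcal S_h$. This covers $\mathcal S_h$ by countably many compact intervals $\mathcal I\subset U$ as above.

It suffices to show that $\mathcal S_h\cap\mathcal I$ is null for the singular part of $\mu$. The other sites are then handled by replacing $\theta$ with $\theta+n\alpha$. If $r=0$, this is immediate from Proposition \ref{prop:center}(b), so let $r\ge1$.

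Apply Proposition \ref{prop:key} with width $h/8$. By the Borel--Cantelli lemma, $\mu$-almost every $E\in\mathcal S_h\cap\mathcal I$ lies in only finitely many $\mathcal B_N$. Fix such an $E$. By Proposition \ref{prop:center}(a), $A_E$ is subexponential on $\T_h$. Let $\mathcal N$ be its set of scales in Proposition \ref{prop:cover}, and put $c=h/(16M)$.

For every large $N\in\mathcal N$, the function $t\mapsto\Pi(E+ie^{-Mt})$ oscillates by at most $e^{-N}$ on $[N,cR(N)]$. These closed intervals form a locally finite cover of a half-line. Any two points of that half-line are therefore joined by a finite chain of distinct intervals. So the total oscillation is at most $\sum_Ne^{-N}$, and $\Pi(E+i\epsilon)$ stays bounded as $\epsilon\to0$. By \eqref{mu}, $\mu(E-\epsilon,E+\epsilon)=O(\epsilon)$. The set of such energies is null for the singular part. \qed

\section{Proofs of the applications}\label{sec:app}

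We use the Fourier transform $\hat g(x)=\sum_ng_ne^{-2\pi inx}$. It turns $\sum_kw_kS^k$ into multiplication by $w$.

\subsection{Proof of Theorem \ref{thm:dual}: positive exponent}
Write $H_\theta=L_{2\cos,w,\alpha,\theta}$. By Theorem \ref{thm:main}, it suffices to show that every $E$ with $L(E)>0$ is subcritical.

Let $L(E,t)$ be the exponent of $T(\cdot+it)$. It is even and convex in $t$, so $L(E,t)\ge L(E)$. By Theorem \ref{thm:ajs} it is affine on each side of $0$ for small $t$. By the same theorem, $T(\cdot+it)$ is uniformly hyperbolic for all small $t\ne0$. By unique ergodicity, its stable and unstable solutions decay uniformly at any rate below $L(E)$. So does the Green's function built from them. Consequently, for some $h>0$, the operator
\begin{equation}\label{hn}
e^{2\pi y}S+e^{-2\pi y}S^{-1}+w\Big(\alpha X-\frac{ia}{2\pi}\Big)-E
\end{equation}
is invertible on $\ell^2(\Z)$ whenever $0<|a|\le h$ and $|y|\le h$.

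For real $x$ put $U_x=e^{2\pi i(x+\alpha X)}$. Then
\[
H^a_{x+iy}-E=\sum_kw_ke^{ak}S^k+e^{-2\pi y}U_x+e^{2\pi y}U_x^{-1}-E.
\]
We have $SU_x=e^{2\pi i\alpha}U_xS$ and $U_0S^{-1}=e^{2\pi i\alpha}S^{-1}U_0$. The irrational rotation algebra is simple. So $S\mapsto U_0$, $U_x\mapsto S^{-1}$ extends to an isomorphism of the $C^*$-algebras these operators generate. It sends $H^a_{x+iy}-E$ to \eqref{hn}, and it preserves invertibility. Thus $E$ is subcritical.

\subsection{Proof of Theorem \ref{thm:dual}: zero exponent}
Fix $\theta\in\T$ and an energy $E$ satisfying the conclusion of Theorem \ref{thm:afk}. The cocycle $T$ is homotopic to a constant, so the angle of the conjugated cocycle is a periodic function. The Birkhoff sums of its derivative are uniformly $o(n)$. Hence
\begin{equation}\label{deg}
\|T_n\|_0=O(1),\qquad\|T_n'\|_0=o(n).
\end{equation}

Call $(g_j)$ a \emph{Weyl sequence} if it is bounded in $\ell^2$ and $(H_\theta-E)g_j\to0$. We claim that $\langle g_j,\V g_j\rangle\to0$ for every such sequence, where $\V=i[H_\theta,X]$. In Fourier space, $\V$ is multiplication by $w'/(2\pi)$. Put $\gamma_j(x)=(\hat g_j(x),e^{2\pi i\theta}\hat g_j(x-\alpha))^\top$. The Weyl condition says that $T\gamma_j-e^{-2\pi i\theta}\gamma_j(\cdot+\alpha)\to0$ in $L^2(\T)$. With $\mathbb J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, the product rule and $T^\top\mathbb JT=\mathbb J$ give
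\[
T_n^\top\mathbb JT_n'=-\sum_{l=0}^{n-1}w'(\cdot+l\alpha)\,T_l^\top\begin{pmatrix}1&0\\0&0\end{pmatrix}T_l.
\]
Therefore, for fixed $n$ and $j\to\infty$,
\[
\int_\T\gamma_j^*\,T_n^\top\mathbb JT_n'\,\gamma_j\,dx=-n\int_\T w'|\hat g_j|^2dx+o(1).
\]
By \eqref{deg}, the left side is $o(n)$ uniformly in $j$. Letting $j\to\infty$ and then $n\to\infty$ proves the claim. By polarization, $\langle\tilde g_j,\V g_j\rangle\to0$ for any two Weyl sequences.

Now suppose also that $f=(H_\theta-E-i0)^{-1}\delta_0$ solves $(H_\theta-E)f=\delta_0$ and satisfies \eqref{fE}. By Section \ref{sec:sub}, this excludes only a Lebesgue null set. Choose $R_j\to\infty$ with $\|f\|_{R_j}^2=O(R_j)$, and put
\[
g_j=R_j^{-1/2}\chi_{R_j}f,\qquad\tilde g_j=\chi_{R_j}^*g_j=\chi_{-R_j}g_j.
\]
By \eqref{comm}, both are Weyl sequences, and
\[
R_j\langle g_j,(H_\theta-E)g_j\rangle=\overline{f_0}-\langle\tilde g_j,\V g_j\rangle.
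\]
The left side is real, so $\Im f_0=0$. For almost every $E$, the number $\pi^{-1}\Im f_0$ is the density of the absolutely continuous part of $\mu_{\delta_0}$. This density therefore vanishes almost everywhere on $\{L=0\}$. Replacing $\theta$ by $\theta+n\alpha$ gives the same for $\delta_n$. \qed

\subsection{Proof of Theorem \ref{thm:small}}
Write $H_\theta=L_{\varepsilon v,w,\alpha,\theta}$, and fix $h\in(0,h_0)$. Let $\mathcal I$ be a compact interval that contains all the spectra for $|\varepsilon|\le1$. Since $w$ is non-constant, there is $r_0\ge1$ that bounds the number of zeros of $w-E$ in $\T_h$, with multiplicity, for all $E\in\mathcal I$.

At $\varepsilon=0$, the operator $H^{\pm a}_\theta$ is multiplication by $w(x\mp ia/(2\pi))$ in Fourier space. For each $E\in\mathcal I$, choose $a\in(0,h/r_0^2)$ so that neither of these two functions takes the value $E$ for real $x$. By compactness, finitely many values of $a$ suffice, with a uniform lower bound on the distance from $E$. A Neumann series now gives $\varepsilon_0(v,w)\in(0,1)$ such that $H^{\pm a}_\theta-E$ are invertible for $|\varepsilon|<\varepsilon_0$ and $\theta\in\T_h$. The frequency plays no role in this choice.

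Fix $E\in\mathcal I$ and apply Proposition \ref{prop:center}. The rank $r$ of the projection $\K J$ does not depend on $\varepsilon$. At $\varepsilon=0$, the kernel of $\K$ is a sum of residues at the zeros $x_i$ of $w-E$ in $\T_{a/(2\pi)}$. Its range lies in the span of the sequences $n^le^{2\pi inx_i}$, with $l$ less than the multiplicity of $x_i$. Hence $r\le r_0$.

By Proposition \ref{prop:center}(a), the convex functions $L^j(y)$ of $A_E$ are bounded by $ra$ in modulus on $[-h,h]$. Their slopes on $[-h/2,h/2]$ are therefore at most $4ra/h<2\pi/r_0$ in modulus. By Theorem \ref{thm:ajs} these slopes vanish. So the exponents $L_j$ do not depend on $y\in(-h/2,h/2)$, and every gap between them comes from a continuous dominated splitting.

Take $h_1>0$ smaller than $a$, $h/2$ and all non-zero $|L_j|$. Let $0<|t|\le h_1$. By unique ergodicity, $e^{-t}A_E$ is uniformly hyperbolic on every circle in $\T_{h_1}$. By Proposition \ref{prop:center}(c), $E$ is subcritical. This holds for every $E\in\mathcal I$, so Theorem \ref{thm:main} completes the proof. \qed

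\end{document}
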